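\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Hy{\mathbb H^3}
\def\pa{\partial}
\def\eps{\varepsilon}
\def\cL{\mathcal L}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\cC{\mathcal C}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cS{\mathcal S}
\def\cA{\mathcal A}
\def\bX{\mathbf X}
\def\bY{\mathbf Y}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{Nonlinear stability of expanding vacuum bubbles\\ in the three-dimensional nonlinear Klein--Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

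\begin{document}
\maketitle

\begin{abstract}
We prove that the expanding bubble of true vacuum, found by Coleman in 1977, is nonlinearly stable as a solution of the scalar field equation in $1+3$ dimensions. The perturbations need no symmetry and the wall need not be thin. Every quartic potential with two minima of different depth is covered. The perturbed solution converges, uniformly in space, to a bubble whose wall follows a null hypersurface determined by a function on the sphere. We compute this function to first order and deduce that, in general, no translate of Coleman's solution describes the limit. In each spatial direction the analysis takes place in similarity variables generated by a Lorentz boost, where the bubble is a steady state and its expansion acts as a damping.
\end{abstract}

\tableofcontents

\section{Introduction}

The basic model of a relativistic first-order phase transition is a real scalar field $\phi$ whose potential $V\in C^\infty(\R)$ has two local minima of different depth. The field solves the nonlinear Klein--Gordon equation
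\be\label{E:KG}
\pa_t^2\phi-\Delta\phi+V'(\phi)=0\qquad\text{in }[0,\infty)\times\R^3 .
\ee
The higher minimum is called the \emph{false vacuum} and the lower one the \emph{true vacuum}. We place the false vacuum at zero:
\[
V(0)=V'(0)=0,\qquad V''(0)=m^2>0 .
\]
The standard example is
\be\label{E:QUARTIC}
V(\phi)=\frac{m^2}{2}\phi^2-\frac{\mathsf a}{3}\phi^3+\frac{\mathsf b}{4}\phi^4,\qquad \mathsf a,\mathsf b>0,\quad 2\mathsf a^2>9m^2\mathsf b .
\ee
Up to an affine change of $\phi$ and an additive constant, this is the general quartic polynomial with two minima of different depth.

According to Kobzarev, Okun and Voloshin~\cite{KOV} and Coleman~\cite{Co}, the false vacuum decays by nucleating a bubble of true vacuum, which then evolves by~\eqref{E:KG}. The growing bubble releases energy in pro\-por\-tion to its volume. This energy drives the wall towards the speed of light. The picture rests on one special solution, which is invariant under the whole Lorentz group. A real bubble is never exactly symmetric, so one needs to know whether nearby solutions behave in the same way for all time. This is the question we answer.

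\subsection{Special expanding solutions}

We make the following three assumptions. Proposition~\ref{P:QUARTIC} verifies them for all the potentials~\eqref{E:QUARTIC}.
\begin{enumerate}
\item[(H1)] There is a smooth positive radial function $Q$ on $\R^4$, the \emph{bounce}, such that
\[
Q''+\frac3\rho Q'=V'(Q),\qquad \lim_{\rho\to\infty}Q(\rho)=0 .
\]
\item[(H2)] On radial functions, the operator $K=-\Delta_{\R^4}+V''(Q)$ has exactly one negative eigenvalue and a trivial kernel.
\item[(H3)] The solution of
\[
q''+\frac3\tau q'+V'(q)=0,\qquad q(0)=Q(0),\quad q'(0)=0,
\]
converges as $\tau\to\infty$ to a value $\phi_+$ with $V'(\phi_+)=0$ and $V''(\phi_+)=M^2>0$.
\end{enumerate}
Define $F:\R\to\R$ by $F(\rho^2)=Q(\rho)$ and $F(-\tau^2)=q(\tau)$. Then
\be\label{E:F}
4\zeta F''+8F'=V'(F),\qquad F(+\infty)=0,\quad F(-\infty)=\phi_+ .
\ee

\begin{definition}[Coleman's expanding bubble]
The function $\Phi(t,x)=F(|x|^2-t^2)$ is a smooth solution of~\eqref{E:KG} with initial data $(Q(|x|),0)$. We call it the \emph{expanding bubble}.
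\end{definition}

The \emph{wall} is the region where $|x|^2-t^2$ is of order one. At time $t$ it has radius about $t$ and thickness about $1/t$.

\subsection{Main results}

Because the wall keeps thinning, a displacement of size $\eps$ changes the field by an amount of order one as soon as $t\gg1/\eps$. The linearization about $\Phi$ therefore cannot describe the long-time dynamics. Our first theorem identifies the correct asymptotic state.

\begin{theorem}[Nonlinear stability of the expanding bubble -- \emph{informal statement}]\label{T:INF1}
Small, smooth, localized perturbations of the expanding bubble, with no symmetry assumption, expand forever. There is a small function $h$ on $\mathbb S^2$ such that at time $t$ the wall approaches the boundary of the convex body with support function $t+h$. Across the wall the field converges to Coleman's profile. Behind the wall it converges to the true vacuum, and ahead of it to the false vacuum.
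\end{theorem}

The rigorous version is Theorem~\ref{T:MAIN}. A translate of $\Phi$ corresponds to an affine function $h(\omega)=a\cdot\omega-a^0$. Our second theorem shows that affine functions are not enough.

\begin{theorem}[The bubble remembers its shape -- \emph{informal statement}]\label{T:INF2}
To first order, $h$ is an explicit integral transform of the initial perturbation, and every spherical harmonic occurs. There are arbitrarily small perturbations which, for large times, stay at a distance of order one from each fixed Poincar\'e transform of $\Phi$.
\end{theorem}

The rigorous version is Theorem~\ref{T:MEMORY}.

\begin{remark}
The wall acquires an unbounded energy, the data are not close to either vacuum, and we assume no small parameter in $V$. We do not treat large perturbations or coupling to gravity, and we do not optimize the rate of convergence.
\end{remark}

\section{Formulation in similarity variables}

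\subsection{Well-posedness on bounded time intervals}

We consider initial data
\be\label{E:DATA}
(\phi,\pa_t\phi)|_{t=0}=(Q(|x|)+\varphi_0,\varphi_1),
\ee
where $\varphi_0,\varphi_1$ are real Schwartz functions. Their size is measured by
\[
\|(\varphi_0,\varphi_1)\|_N:=\sum_{|\alpha|\le N}\|\langle x\rangle^N\pa^\alpha(\varphi_0,\varphi_1)\|_{L^2(\R^3)} .
\]
The range of $F$ is bounded. We modify $V$ outside a neighbourhood of the closure of this range so that $V''$ has compact support. This is harmless, because estimate~\eqref{E:MAIN} below shows that the solution never leaves the neighbourhood.

The nonlinearity is now globally Lipschitz. Standard weighted energy estimates give a unique global smooth solution. On bounded time intervals it is Schwartz in $x$ and depends smoothly on the data. For all $T$ and $k$ there is $N$ such that
\be\label{E:FINITE}
\sup_{0\le t\le T}\sum_{|\alpha|\le k}\|\langle x\rangle^k\pa_{t,x}^\alpha(\phi-\Phi)\|_{L^\infty}\lesssim_{T,k}\|(\varphi_0,\varphi_1)\|_N
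\ee
whenever the norm on the right is at most one. We use~\eqref{E:FINITE} only for finitely many absolute values of $T$ and $k$, and this fixes $N$. Implicit constants may depend on $V$ and $Q$, but not on the perturbation.

\subsection{Properties of the profile}

\begin{lemma}\label{L:PROFILE}
The function $F$ is smooth on $\R$, and each of its derivatives is $O(e^{-c\sqrt\zeta})$ as $\zeta\to+\infty$, for some $c>0$. Moreover $Q(0)\notin\{0,\phi_+\}$, and
\be\label{E:QDECAY}
|q(\tau)-\phi_+|+|q'(\tau)|\lesssim\tau^{-3/2},\qquad \tau\ge1 .
\ee
\end{lemma}

\begin{proof}
Smoothness at $\zeta=0$ follows from the identity $F'(\zeta)=\frac14\int_0^1\theta V'(F(\theta\zeta))\,d\theta$. The exponential decay is the usual consequence of $V''(0)>0$. If $Q(0)$ were a critical point of $V$, then $Q$ would be constant, contrary to (H1).

For large $\tau$, the quantity
\[
e=\tfrac12(q')^2+V(q)-V(\phi_+)+\tfrac{3}{2\tau}(q-\phi_+)q'
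\]
is comparable to $(q')^2+(q-\phi_+)^2$. It satisfies $e'=-\frac3\tau\big(1+O(|q-\phi_+|+\tau^{-1})\big)e$. This gives first $e\lesssim\tau^{-2}$, and then $e\lesssim\tau^{-3}$.
\end{proof}

\begin{proposition}\label{P:QUARTIC}
Every potential~\eqref{E:QUARTIC} satisfies \emph{(H1)--(H3)}.
\end{proposition}

\begin{proof}
After rescaling, the equation for $Q$ becomes $-\Delta Q+\mu Q=Q^2-Q^3$ on $\R^4$, with $\mu=m^2\mathsf b/\mathsf a^2\in(0,\frac29)$. We quote two results.
\begin{itemize}
\item For these $\mu$ there is exactly one positive solution tending to zero at infinity, up to translation. It is radial, and the kernel of the linearized operator is spanned by its first derivatives~\cite{LR}.
\item A positive solution is obtained by dilating a minimizer of $\int|\nabla w|^2$ under the constraint $\int V(w)=-1$~\cite{CGM,BL}.
\end{itemize}
The first gives (H1) and the triviality of the radial kernel. By the second and uniqueness, $K$ is nonnegative on a hyperplane, so it has at most one negative eigenvalue. It has at least one, because $KQ'=-3\rho^{-2}Q'$. This proves (H2).

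The function $\frac12(Q')^2-V(Q)$ decreases to zero, so $V(Q(0))<0$. The energy $\frac12(q')^2+V(q)$ has derivative $-\frac3\tau(q')^2$. Hence $q$ stays in the interval $\{V<0\}$, whose only critical point is the nondegenerate minimum $\phi_+$. If the energy had a limit above $V(\phi_+)$, then $q$ would approach a periodic orbit of $q''+V'(q)=0$, and $\int^\infty\tau^{-1}(q')^2d\tau$ would diverge. This is impossible, and (H3) follows.
\end{proof}

\subsection{Nonlinear stability in similarity variables}

Single out the direction $e_1$ and put
\[
u=t-x_1,\qquad v=t+x_1,\qquad y=(x_2,x_3).
\]
On $\{v>0\}$ we introduce the \emph{similarity variables}
\be\label{E:SIM}
s=\log v,\qquad z=-uv=x_1^2-t^2 .
\ee
A boost along $e_1$ translates $s$ and fixes $(z,y)$. Since $\pa_u=-e^s\pa_z$ and $\pa_v=e^{-s}(\pa_s+z\pa_z)$, equation~\eqref{E:KG} becomes
\be\label{E:KGSIM}
-4\pa_z(\pa_s+z\pa_z)\phi-\Delta_y\phi+V'(\phi)=0 .
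\ee
The expanding bubble is the steady state $\Phi=F(z+|y|^2)$. We work on the cylinder
\[
\cC=\{s\ge0\}\times\Omega,\qquad \Omega=\{(z,y):z\ge-4,\ y\in\R^2\}.
\]
In Cartesian terms,
\be\label{E:CPLUS}
\cC\cap\{t\ge3\}=\big\{t\ge3,\ x_1\ge\sqrt{t^2-4}\big\}.
\ee
The lateral boundary of this set is spacelike. Hence the set contains the part above $t=3$ of the backward light cone of each of its points.

For $h\in C^\infty(\mathbb S^2)$ we define
\be\label{E:DH}
d_h(x)=\max_{\omega\in\mathbb S^2}\big(x\cdot\omega-h(\omega)\big),\qquad A_h(\omega)=h(\omega)\omega+\nabla_{\mathbb S^2}h(\omega).
\ee
For small $h$ and large $t$, the set $\{d_h\le t\}$ is the convex body with support function $t+h$. If $\omega$ realizes the maximum in~\eqref{E:DH}, then
\be\label{E:NORMAL}
x=A_h(\omega)+d_h(x)\,\omega .
\ee

\begin{theorem}[Nonlinear stability of the expanding bubble]\label{T:MAIN}
Assume \emph{(H1)--(H3)}. There exist $N\in\mathbb N$, $\delta\in(0,\frac18)$ and $\eps_0,C>0$ with the following property. If
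\[
\eps:=\|(\varphi_0,\varphi_1)\|_N\le\eps_0,
\]
then the solution of~\eqref{E:KG}, \eqref{E:DATA} is global and smooth. There is a unique $h\in C^\infty(\mathbb S^2)$ such that, with $\zeta=d_h(x)^2-t^2$,
\be\label{E:MAIN}
|\phi(t,x)-F(\zeta)|\le C\eps\,(1+t)^{-\delta}\langle\zeta\rangle^{-1/2}\qquad\text{for all } t\ge0,\ x\in\R^3 .
\ee
It satisfies $\|h\|_{C^8}\le C\eps$. Behind the wall we have
\be\label{E:BEHIND}
|\phi(t,x)-\phi_+|\le C\langle\zeta\rangle^{-3/4}\qquad\text{for }\zeta\le0 .
\ee
Finally, for every $O\in SO(3)$,
\be\label{E:BOOSTED}
\sum_{|\alpha|\le5}\Big|\pa_{s,z,y}^\alpha\big[\phi\big(t,A_h(Oe_1)+Ox\big)-\Phi(t,x)\big]\Big|\le C\eps e^{-\delta s}\qquad\text{on }\cC\cap\{t\ge4\}.
\ee
\end{theorem}

Estimate~\eqref{E:BOOSTED} says that an observer who rides with the wall in the direction $\omega$ sees the solution converge to Coleman's bubble centred at $A_h(\omega)$. Different observers may find different centres.

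\begin{theorem}[First variation of the asymptotic shape]\label{T:MEMORY}
Assume \emph{(H1)--(H3)}.
\begin{enumerate}
\item[(1)] For the perturbation $\kappa(\varphi_0,\varphi_1)$, we have $h=\kappa h_1+O(\kappa^2)$ uniformly on $\mathbb S^2$ as $\kappa\to0$, where
\be\label{E:H1}
h_1(\omega)=-\frac{\displaystyle\int_{x\cdot\omega>0}F'(|x|^2)\big(\varphi_0+(x\cdot\omega)\varphi_1\big)\,dx}{\displaystyle\int_{\R^3}|x_1|F'(|x|^2)^2\,dx}.
\ee
Every finite sum of spherical harmonics equals $h_1$ for some $\varphi_0,\varphi_1\in C_c^\infty(\R^3)$.
\item[(2)] If $h$ is not the restriction of an affine function, then for every $(a^0,a)\in\R^{1+3}$
\[
\liminf_{t\to\infty}\|\phi(t,\cdot)-\Phi(t-a^0,\cdot-a)\|_{L^\infty}\ge\min\{Q(0),|Q(0)-\phi_+|\}>0 .
\]
\end{enumerate}
\end{theorem}

\subsection{Comments and methodology}

Nonspherical bubbles were studied in the physics literature by Adams, Freese and Widrow~\cite{AFW} and by Garriga and Vilenkin~\cite{GV}. In the thin-wall approximation the wall is a timelike hypersurface of constant mean curvature. Garriga and Vilenkin found that its linear fluctuations solve a Klein--Gordon equation of negative squared mass on de Sitter space.

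The closest rigorous work is that of Wong~\cite{Wo}, on the nonlinear thin-wall model. He proved future stability of the expanding hypersurfaces in a sense adapted to their cosmological horizons, and he showed that stability modulo the symmetries fails. Theorem~\ref{T:MEMORY}(2) is the counterpart of that phenomenon for the field equation. The thin-wall model has no bulk field, so it says nothing about the wall profile, radiation, or the interior of the bubble.

For semilinear wave equations, the motion of thin interfaces has been justified on bounded time intervals~\cite{GJ,DJM}. Cuccagna~\cite{Cu} proved asymptotic stability of the flat static wall between two vacua of equal depth. To our knowledge, Theorem~\ref{T:MAIN} is the first nonlinear stability theorem for the expanding bubble as a solution of~\eqref{E:KG}.

Our strategy comes from the work of Had\v zi\'c and Jang~\cite{HJ} on expanding stars in the mass-critical Euler--Poisson system. For self-similar expansion, they use the scaling symmetry to turn the star into a steady state. The expansion then appears as a damping term, and the only growing mode is explained by a conservation law. For linear expansion, they commute with spatial derivatives only, exploit coefficients that are integrable in time, and obtain a limit that need not belong to the original family. We use both mechanisms, the first at the wall and the second behind it.

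At the wall, a Lorentz boost takes the place of scaling. The first term of~\eqref{E:KGSIM} is $-4(\pa_s+z\pa_z+1)\phi_z$, which damps $\|\phi_z\|_{L^2}$ at the rate $e^{-s/2}$. The modes that do not decay are the three translations
\[
\pa_u\Phi=-e^sF',\qquad \nabla_y\Phi=2yF'.
\]
To show that there are no others, we use two Lorentz generators which raise the growth rate of a mode by one. They reduce the spectral problem to an ordinary differential equation governed by (H2). We then remove the three modes by a translation, separately in each direction $\omega$. Thus a modulation by an arbitrary function on the sphere is replaced by a family of three-dimensional modulations, and no derivatives are lost. Compatibility between neighbouring directions forces the translation to have the form $A_h(\omega)$.

Behind the wall we use $h$ to build a family of straight timelike lines that follows the perturbed bubble. In the resulting comoving coordinates, space expands linearly. The perturbation does not have finite energy on the corresponding hyperboloids, so we use energies localized by exponential weights.

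Several other tools have known sources. Modulating in each backward light cone is familiar from the blow-up theory of semilinear waves~\cite{MZ,DS}. The treatment of a stationary region with a horizon by Fredholm theory and contour shifting follows~\cite{Va,HV}. Our multiplier is in the spirit of the red-shift and weighted estimates of Dafermos and Rodnianski~\cite{DR}. Symmetry generators are used to organize de Sitter quasinormal modes in~\cite{JLLNS}. Support functions of convex domains in Minkowski space appear in~\cite{Bo}. The final integration along timelike rays is Klainerman's~\cite{Kl}.

Section~\ref{S:WALL} treats the wall. Section~\ref{S:INT} treats the interior and completes the proofs of Theorems~\ref{T:MAIN} and~\ref{T:MEMORY}. The appendices contain the spectral theory and the weighted embeddings.

\section{Nonlinear stability of the wall}\label{S:WALL}

Writing $\phi=\Phi+\psi$ in~\eqref{E:KGSIM}, we obtain $\cL\psi=\cN(\psi)$, where
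\begin{align*}
\cL&=-4\pa_z(\pa_s+z\pa_z)-\Delta_y+m^2+W,\qquad W=V''(\Phi)-m^2,\\
\cN(\psi)&=-\psi^2\int_0^1(1-\theta)V'''(\Phi+\theta\psi)\,d\theta .
\end{align*}
By Lemma~\ref{L:PROFILE}, $\Phi$ and $W$ belong to the space $\mathscr S$ of Schwartz functions on $\Omega$, smooth up to the boundary. Replacing $\pa_s$ by $\nu\in\mathbb C$ gives the stationary operators
\[
\cL_0(\nu)=-4\nu\pa_z-4\pa_zz\pa_z-\Delta_y+m^2,\qquad \cL(\nu)=\cL_0(\nu)+W .
\]
No boundary condition is imposed at $z=-4$.

Let $\lambda=z+5\ge1$, and let $\|\cdot\|$ denote the norm of $L^2(\Omega)$. We define the spaces $\cX$ and $\cY$ by
\[
\|\psi\|_{\cX}^2=\|\lambda^{1/4}\psi_z\|^2+\|\lambda^{-1/4}\nabla_y\psi\|^2+\|\lambda^{-1/4}\psi\|^2,\qquad \|f\|_{\cY}=\|\lambda^{1/4}f\| .
\]
The spaces $\cX^k$ and $\cY^k$ consist of the functions whose $(z,y)$-derivatives of order at most $k$ lie in $\cX$ and $\cY$ respectively.

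The following two lemmas are proved in Appendix~\ref{A:SPEC}.

\begin{lemma}[The free resolvent]\label{L:FREE}
For $\re\nu>-\frac14$ and $f\in\cY$, the equation $\cL_0(\nu)\psi=f$ has exactly one solution $\psi=R_0(\nu)f$ in $\cX$. The operator $R_0(\nu):\cY\to\cX$ is holomorphic in $\nu$. Uniformly for $\re\nu\ge-\frac18$, and for all $k\ge0$ and $\mu\ge0$,
\begin{align}
\|\psi\|_{\cX^k}&\lesssim_k\|f\|_{\cY^k},\label{E:R1}\\
\|\lambda^{-1}\psi\|&\lesssim\langle\nu\rangle^{-1/2}\|f\|_{\cY},\label{E:R2}\\
\|\lambda^\mu\psi\|+\|\lambda^{\mu+1/2}\psi_z\|&\lesssim_\mu\|\lambda^\mu f\|+\langle\nu\rangle\|\lambda^\mu\psi_z\|+\|\psi\|_{\cX}.\label{E:R3}
\end{align}
For these $\nu$, the operator $R_0(\nu)$ maps $\mathscr S$ into itself and commutes with $\nabla_y$, and $\pa_zR_0(\nu)=R_0(\nu+1)\pa_z$ on $\cY^1$.
\end{lemma}

Let $\cM(\nu)$ be the space of solutions of $\cL\psi=0$ of the form $e^{\nu s}\sum_{j=0}^Js^jw_j(z,y)$ with $w_j\in\cX$.

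\begin{lemma}[Mode stability]\label{L:MODES}
If $\re\nu\ge0$ and $\nu\notin\{0,1\}$, then $\cM(\nu)=\{0\}$. Moreover,
\[
\cM(1)=\operatorname{span}\{\pa_u\Phi\},\qquad \cM(0)=\operatorname{span}\{\pa_{y_1}\Phi,\pa_{y_2}\Phi\}.
\]
\end{lemma}

Multiplication by $W$ is compact from $\cX$ to $\cY$, by Rellich's theorem and the decay of $W$. By~\eqref{E:R2},
\be\label{E:LARGENU}
\|WR_0(\nu)\|_{\cY\to\cY}\lesssim\langle\nu\rangle^{-1/2},\qquad\re\nu\ge-\tfrac18 .
\ee
The analytic Fredholm theorem shows that $R(\nu)=R_0(\nu)(1+WR_0(\nu))^{-1}$, the inverse of $\cL(\nu)$, is meromorphic on $\re\nu>-\frac14$. In the half-plane $\re\nu\ge-\frac18$ it has finitely many poles, and it is uniformly bounded for large $|\nu|$. At each pole, $\cM(\nu)\neq\{0\}$. By Lemma~\ref{L:MODES} we may therefore \emph{fix $\delta\in(0,\frac18)$ such that $0$ and $1$ are the only poles with $\re\nu\ge-\delta$.}

\begin{definition}[Space-time norms]
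Let $\bX$ and $\bY$ be the spaces of real functions on $\cC$ that vanish for $t\le3$ and have finite norms
\begin{align*}
\|\psi\|_{\bX}^2&=\int_0^\infty e^{2\delta s}\Big(\sum_{|\alpha|\le8}\|\pa^\alpha\psi\|_{\cX}^2+\sum_{|\alpha|\le7}\big(\|\lambda^{1/4}\pa^\alpha\psi\|^2+\|\lambda^{3/4}\pa^\alpha\psi_z\|^2\big)\Big)ds,\\
\|f\|_{\bY}^2&=\int_0^\infty e^{2\delta s}\sum_{|\alpha|\le8}\|\pa^\alpha f\|_{\cY}^2\,ds,
\end{align*}
where $\pa=(\pa_s,\pa_z,\nabla_y)$.
\end{definition}

By~\eqref{E:CPLUS}, such functions vanish for $s\le1$, and we extend them by zero to $s<0$.

\begin{theorem}[Convergence in each direction]\label{T:WALL}
Let $\eps=\|(\varphi_0,\varphi_1)\|_N$ be sufficiently small. There is a smooth map $O\mapsto(\psi_O,A(O))$ from $SO(3)$ to $\bX\times\R^3$, with $C^8$ norm $O(\eps)$, such that
\be\label{E:WALL}
\phi(t,A(O)+Ox)=\Phi(t,x)+\psi_O(t,x)\qquad\text{on }\cC\cap\{t\ge4\}.
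\ee
Moreover $A(O)=A_h(Oe_1)$ for some $h\in C^\infty(\mathbb S^2)$ with $\|h\|_{C^8}\lesssim\eps$.
\end{theorem}

We first prove the linear estimate on which this theorem rests.

\subsection{Linear decay estimates}

Fix a smooth function $\chi(t)$ which vanishes for $t\le3$ and equals one for $t\ge4$. The symbol $\nabla\Phi$ denotes the gradient in $x$.

\begin{proposition}\label{P:LINEAR}
There are bounded linear maps $\cS:\bY\to\bX$ and $\cA:\bY\to\R^3$ such that
\be\label{E:LINEAR}
\cL\big(\cS f+\chi\,\cA f\cdot\nabla\Phi\big)=f\qquad\text{on }\cC .
\ee
If $f=\cL(\chi\,a\cdot\nabla\Phi)$ with $a\in\R^3$, then $\cS f=0$ and $\cA f=a$.
\end{proposition}

\begin{proof}
The restrictions to $\cC$ of functions in $C_c^\infty(\{t>3\})$ are dense in $\bY$. To see this, truncate, shift slightly towards larger $s$ and smaller $z$, and mollify. It thus suffices to construct and bound $\cS f$ and $\cA f$ for such $f$.

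\smallskip\noindent\emph{Step 1: Laplace transform.}
Let $\psi$ be the retarded solution of $(\pa_t^2-\Delta+V''(\Phi))\psi=f$. By~\eqref{E:CPLUS}, its restriction to $\cC$ depends only on $f|_{\cC}$. It is smooth, it vanishes for $t\le3$, and it has compact support on each slice $\{s\}\times\Omega$. The computation leading to~\eqref{E:MULT} below, with $\pa_s$ in place of $\nu$, gives
\[
2\frac{d}{ds}\|\lambda^{1/4}\psi_z\|^2+c\|\psi\|_{\cX}^2\le\|f-W\psi\|_{\cY}\|\lambda^{1/4}\psi_z\|
\]
for some $c>0$. By Young's and Gr\"onwall's inequalities, $e^{-\sigma s}\psi\in L^2_s\cX$ for large $\sigma$. Hence $\hat\psi(\nu)=\int e^{-\nu s}\psi\,ds$ is defined for large $\re\nu$, and there it equals $R(\nu)\hat f(\nu)$.

The function $\hat f$ is entire and decays rapidly in vertical strips. Moving the contour in the inversion formula to $\re\nu=-\delta$, we find
\[
\psi=\psi_\flat+\sum_{\nu_0\in\{0,1\}}\operatorname*{Res}_{\nu=\nu_0}e^{\nu s}R(\nu)\hat f(\nu),\qquad \psi_\flat=\frac1{2\pi i}\int_{\re\nu=-\delta}e^{\nu s}R(\nu)\hat f(\nu)\,d\nu .
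\]
The residue at $\nu_0$ lies in $\cM(\nu_0)$. Since $f$ is supported in $s\ge0$, we have $\|\hat f(\nu)\|_{\cY}\lesssim\|f\|_{\bY}$ for $\re\nu\ge-\delta/2$. Lemma~\ref{L:MODES} therefore gives
\be\label{E:EXPANSION}
\psi=\psi_\flat+b_0\pa_u\Phi+b\cdot\nabla_y\Phi,\qquad |b_0|+|b|\lesssim\|f\|_{\bY},
\ee
with real coefficients $b_0$ and $b$.

\smallskip\noindent\emph{Step 2: The decaying part.}
On the line $\re\nu=-\delta$, the function $w=R(\nu)\hat f$ satisfies $\|w\|_{\cX}\lesssim\|\hat f\|_{\cY}$ and $w=R_0(\nu)(\hat f-Ww)$. For $k\ge1$ we have $\|Ww\|_{\cY^k}\lesssim\|w\|_{\cX^{k-1}}$. By~\eqref{E:R1} and induction on $k$,
\[
\|w\|_{\cX^k}\lesssim_k\|\hat f\|_{\cY^k}.
\]
A derivative $\pa^\beta_{z,y}w$ containing $j$ derivatives in $z$ solves $\cL_0(\nu+j)\pa^\beta w=\pa^\beta(\hat f-Ww)$. Applying~\eqref{E:R3} with $\mu=\frac14$, we obtain
\[
\|\lambda^{1/4}\pa^\beta w\|+\|\lambda^{3/4}\pa^\beta w_z\|\lesssim\langle\nu\rangle\|\hat f\|_{\cY^{|\beta|}} .
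\]
We multiply these bounds by powers of $|\nu|$ and use Plancherel's theorem. It follows that the integral defining $\|\psi_\flat\|_{\bX}^2$ is $O(\|f\|_{\bY}^2)$.

\smallskip\noindent\emph{Step 3: Conclusion.}
Set $\cA f=(-b_0,b)$ and $\cS f=\psi-\chi\,\cA f\cdot\nabla\Phi$. Then~\eqref{E:LINEAR} holds, and $\cS f$ vanishes for $t\le3$. Since $\pa_{x_1}=\pa_v-\pa_u$, equation~\eqref{E:EXPANSION} gives
\[
\cS f=\psi_\flat+b_0\pa_v\Phi+(1-\chi)\,\cA f\cdot\nabla\Phi .
\]
Here $\pa_v\Phi=e^{-s}zF'(z+|y|^2)$. On the support of $1-\chi$ we have $z\ge e^{2s}-8e^s$, so the last term and its derivatives decay faster than any power of $e^{-s}$, $\lambda^{-1}$ and $\langle y\rangle^{-1}$. Hence $\|\cS f\|_{\bX}\lesssim\|f\|_{\bY}$.

Finally, let $f=\cL(\chi\,a\cdot\nabla\Phi)$. This function is supported in $3\le t\le4$ and lies in $\bY$. Uniqueness in backward light cones gives $\cS f=\chi\,(a-\cA f)\cdot\nabla\Phi$. The right-hand side belongs to $\bX$ only if $a=\cA f$.
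\end{proof}

\subsection{Proof of Theorem~\ref{T:WALL}}

\emph{Step 1: Choice of the translation.}
For $O\in SO(3)$ and $|a|\le1$, put
\[
w(t,x)=\phi(t,O(x+a))-\Phi(t,x),\qquad G(a,O)=\cL(\chi w)-\cN(\chi w).
\]
Since $\cL w=\cN(w)$, the function $G$ is supported in $3\le t\le4$. On this part of $\cC$, the weights $e^s$ and $\lambda$ and the coefficients of the vector fields $\pa_s=x_1\pa_t+t\pa_{x_1}$ and $\pa_z=-v^{-1}\pa_u$ grow at most polynomially in $x$. Also $ds\,dz=du\,dv$. Therefore $G$ is a smooth function of $(a,O)$ with values in $\bY$.

Let $G_0$ be the same expression for the unperturbed solution $\phi=\Phi$. It does not depend on $O$, and
\[
G_0(0)=0,\qquad DG_0(0)a=\cL(\chi\,a\cdot\nabla\Phi).
\]
By~\eqref{E:FINITE}, the difference $G-G_0$ is $O(\eps)$ in $C^9$, provided that $N$ is large enough.

Consider the following system for $(\psi,a)\in\bX\times\R^3$:
\be\label{E:SYSTEM}
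\psi-\cS\big(\cN(\psi)+G(a,O)\big)=0,\qquad \cA\big(\cN(\psi)+G(a,O)\big)=0 .
\ee
By Lemma~\ref{L:EMBED}, the map $\cN:\bX\to\bY$ is smooth and vanishes to second order at zero. If $G$ is replaced by $G_0$, the left-hand side of~\eqref{E:SYSTEM} vanishes at the origin. By Proposition~\ref{P:LINEAR}, its derivative there is the identity. The contraction mapping principle thus gives a unique small solution $(\psi_O,a(O))$ of~\eqref{E:SYSTEM}. By the implicit function theorem it is smooth in $O$, and its $C^8$ norm is $O(\eps)$.

From~\eqref{E:LINEAR} and~\eqref{E:SYSTEM} we get $\cL\psi_O=\cN(\psi_O)+G$ on $\cC$. The function $\chi w$ solves the same equation. Both are $C^2$ and vanish for $t\le3$. By~\eqref{E:CPLUS} and uniqueness in backward light cones, they coincide. This proves~\eqref{E:WALL} with $A(O)=Oa(O)$.

\smallskip\noindent\emph{Step 2: Compatibility of neighbouring directions.}
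Let $J$ be an antisymmetric matrix. Replace $O$ by $Oe^{\theta J}$ in~\eqref{E:WALL} and differentiate at $\theta=0$. Write $\dot A$ and $\dot\psi\in\bX$ for the derivatives, and set $c=O^{-1}\dot A$. Since $Jx\cdot\nabla\Phi=0$, we obtain
\be\label{E:COMPAT}
2(c\cdot x)F'(z+|y|^2)=\dot\psi-(c+Jx)\cdot\nabla\psi_O .
\ee
Fix $(z,y)$ and let $s\to\infty$. Then $x_1=\frac12e^s+O(e^{-s})$, while the first component of $Jx$ depends only on $y$. By Lemma~\ref{L:EMBED}, the functions $\dot\psi$ and $\nabla_y\psi_O$ are $O(e^{-\delta s})$, and $\pa_{x_1}\psi_O=O(e^{(1-\delta)s})$. So the right-hand side of~\eqref{E:COMPAT} is $O(e^{(1-\delta)s})$. This forces $c_1=0$, that is,
\be\label{E:ENVELOPE}
Oe_1\cdot\dot A=0 .
\ee
If in addition $Je_1=0$, then $c+Jx$ is bounded and has no first component. The right-hand side of~\eqref{E:COMPAT} then tends to zero, and so $c=0$.

Hence $A$ is constant on the connected fibres of the map $O\mapsto\omega=Oe_1$, and it defines a smooth function of $\omega$. Put $h=\omega\cdot A$. By~\eqref{E:ENVELOPE}, $\nabla_{\mathbb S^2}h$ is the tangential part of $A$. Thus $A=A_h$. \qed

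\section{Nonlinear stability of the interior}\label{S:INT}

Let $\Hy\subset\R^{1+3}$ be the unit future hyperboloid, with points $n=(\cosh r,\sinh r\,\omega)$. In this section $\nabla$ is its covariant derivative. Let $h$ be given by Theorem~\ref{T:WALL}. Choose a smooth function $\vartheta(r)$ that vanishes for $r\le1$ and equals one for $r\ge2$. We define
\[
H(n)=\vartheta(r)\sinh r\,h(\omega),\qquad Z(n)=\nabla H-Hn\in\R^{1+3},
\]
and introduce the flow map
\be\label{E:ETA}
\eta(\tau,n)=\tau n+Z(n),\qquad\tau\ge1 .
\ee
A direct computation gives
\be\label{E:Z}
Z(n)=(0,A_h(\omega))\qquad\text{for }r\ge2 .
\ee
In particular $|Z|\lesssim\eps$ everywhere, in the Euclidean norm.

For tangent vector fields on $\Hy$, the ambient derivative is $\pa_XY=\nabla_XY+\langle X,Y\rangle n$. Therefore
\[
dZ=B:=\nabla^2H-H\,\mathrm{Id},
\]
which is a symmetric endomorphism of $T\Hy$. By~\eqref{E:Z}, for $r\ge2$ it annihilates $\pa_r$ and acts on the angular directions as $(\nabla^2_{\mathbb S^2}h+h\,\mathrm{Id})/\sinh r$. It follows that
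\be\label{E:B}
\sum_{j\le6}|\nabla^jB|\lesssim\eps e^{-r}.
\ee
The pull-back of the Minkowski metric by $\eta$ is $-d\tau^2+|(\tau+B)\,dn|^2$.

We measure the deviation from the interior of Coleman's bubble by
\[
\xi(\tau,n)=\tau^{3/2}\big(\phi(\eta(\tau,n))-q(\tau)\big).
\]
Equation~\eqref{E:KG} and the equation for $q$ give
\be\label{E:XI}
\xi_{\tau\tau}-\tau^{-2}\dv(g\nabla\xi)+M^2\xi=\mathcal R,
\ee
where
\begin{align*}
\mathcal R={}&\tfrac34\tau^{-2}\xi+\tau^{-2}\beta\cdot\nabla\xi-k\Big(\xi_\tau-\frac{3\xi}{2\tau}+\tau^{3/2}q'\Big)+\xi\int_0^1\big[M^2-V''(q+\theta\tau^{-3/2}\xi)\big]d\theta,\\
g={}&(1+B/\tau)^{-2},\qquad \beta=g\nabla\log\det(1+B/\tau),\qquad k=\operatorname{tr}(\tau+B)^{-1}-\frac3\tau .
\end{align*}
By~\eqref{E:B}, the following bounds hold together with five covariant derivatives:
\be\label{E:COEFF}
|g-\mathrm{Id}|+|\beta|\lesssim\eps\tau^{-1},\qquad |\pa_\tau g|\lesssim\eps\tau^{-2},\qquad |k|\lesssim\eps e^{-r}\tau^{-2}.
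\ee

\begin{theorem}[Decay behind the wall]\label{T:INT}
If $\eps$ is sufficiently small, then $|\xi(\tau,n)|\lesssim\eps e^{-\delta r}$ for all $\tau\ge1$ and $n\in\Hy$.
\end{theorem}

\subsection{Initial bounds and energy estimates}

\begin{lemma}\label{L:DATA}
At $\tau=1$ we have $\sum_{j\le5}|\nabla^j\xi|+\sum_{j\le4}|\nabla^j\xi_\tau|\lesssim\eps e^{-\delta r}$.
\end{lemma}

\begin{proof}
For $r\le3$ this follows from~\eqref{E:FINITE} and the smallness of $Z$.

Let $n_0=(\cosh r_0,\sinh r_0\,\omega_0)$ with $r_0>3$. After a rotation we may assume that $\omega_0=e_1$. Let $\Lambda$ be the boost along $e_1$ that maps $n_0$ to $(1,0,0,0)$. By~\eqref{E:WALL} and~\eqref{E:Z}, for $(\tau,n)$ near $(1,n_0)$,
\[
\phi(\eta(\tau,n))=\big(\Phi+\psi\circ\Lambda^{-1}\big)\big(\tau\Lambda n+\Lambda(Z(n)-Z(n_0))\big),
\]
where $\psi$ is the function given by Theorem~\ref{T:WALL}. We have used that $\Phi$ is boost invariant.

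We take $\Lambda n$ as a coordinate near $n_0$. The map $\Lambda$ is an isometry of $\Hy$, and $dZ=B$. So~\eqref{E:B} shows that $\Lambda(Z(n)-Z(n_0))$ is $O(\eps e^{-r_0})$ in $C^6$.

Near $(1,0,0,0)$ the similarity variables are smooth coordinates, centred at $(s,z,y)=(0,-1,0)$. Composition with $\Lambda^{-1}$ replaces $s$ by $s+r_0$. By Lemma~\ref{L:EMBED}, $\psi\circ\Lambda^{-1}$ is $O(\eps e^{-\delta r_0})$ in $C^5$ near this point. Since $\Phi(\tau\Lambda n)=q(\tau)$, the claim follows.
\end{proof}

For $n_0\in\Hy$ with radial coordinate $r_0$, let $\mathsf w(n)=\exp(-\frac94\operatorname{dist}(n,n_0))$. A ball of radius $R$ in $\Hy$ has volume $O(e^{2R})$, and $2\delta<\frac14$. Hence
\be\label{E:WEIGHT}
\int_{\Hy}\mathsf w\,e^{-2\delta r}\lesssim e^{-2\delta r_0}.
\ee
We define the localized energy
\[
\mathcal E_{n_0}(\tau)=\sum_{j\le4}\int_{\Hy}\mathsf w\Big(|\nabla^j\xi_\tau|^2+\tau^{-2}|\nabla\nabla^j\xi|_g^2+M^2|\nabla^j\xi|^2\Big),
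\]
where $g$ contracts the outermost derivative. The norms of $(\xi,\xi_\tau)$ in $H^5\times H^4$ of unit balls are bounded, uniformly in the ball, on each bounded $\tau$-interval. This follows from Lemma~\ref{L:DATA}, finite speed of propagation, and the boundedness of the derivatives of $V'$. In particular $\mathcal E_{n_0}$ is finite and $\sup_n|\xi|$ is continuous in $\tau$.

\begin{lemma}[High-order energy estimate]\label{L:ENERGY}
Suppose that $|\xi|\le1$ on $[1,T]\times\Hy$. Then
\[
\mathcal E_{n_0}(\tau)^{1/2}\lesssim\eps e^{-\delta r_0}\tau^{3/4},\qquad1\le\tau\le T,
\]
with a constant independent of $T$ and $n_0$.
\end{lemma}

\begin{proof}
Apply $\nabla^j$, $j\le4$, to~\eqref{E:XI}. The curvature is constant and~\eqref{E:COEFF} holds, so the commutator with $\tau^{-2}\dv(g\nabla\,\cdot\,)$ is bounded by
\[
C\tau^{-2}\sum_{i\le j}|\nabla^i\xi|+C\tau^{-3}|\nabla^{j+1}\xi| .
\]
Its norm in $L^2(\mathsf w)$ is $O(\tau^{-2}\mathcal E_{n_0}^{1/2})$.

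The same bound holds for $\nabla^j$ of each term of $\mathcal R$, with two exceptions.
\begin{itemize}
\item The source $k\tau^{3/2}q'$ contributes $O(\eps e^{-\delta r_0}\tau^{-2})$, by~\eqref{E:QDECAY}, \eqref{E:COEFF} and~\eqref{E:WEIGHT}.
\item The last term is a smooth function of $\xi\in[-1,1]$ that vanishes at zero. By~\eqref{E:QDECAY}, all its derivatives are $O(\tau^{-3/2})$. We apply Moser's inequality on a covering by unit balls with bounded overlap, on each of which $\mathsf w$ is comparable to a constant. The contribution is $O(\tau^{-3/2}\mathcal E_{n_0}^{1/2})$.
\end{itemize}

Now multiply by $2\mathsf w\nabla^j\xi_\tau$ and integrate by parts, using $|\nabla\mathsf w|\le\frac94\mathsf w$. With $P_j=|\nabla^j\xi_\tau|$ and $D_j=\tau^{-1}|\nabla\nabla^j\xi|_g$, we obtain
\[
\mathcal E_{n_0}'\le\frac1\tau\sum_{j\le4}\int\mathsf w\Big(\frac92P_jD_j-2D_j^2\Big)+C\tau^{-3/2}\mathcal E_{n_0}+C\eps e^{-\delta r_0}\tau^{-2}\mathcal E_{n_0}^{1/2}.
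\]
The negative term comes from differentiating the factor $\tau^{-2}$, so it is due to the expansion. Since
\[
\tfrac92PD-2D^2\le\tfrac32P^2+\tfrac{11}8D^2,
\]
the first term on the right is at most $\frac3{2\tau}\mathcal E_{n_0}$. Lemma~\ref{L:DATA} and~\eqref{E:WEIGHT} give $\mathcal E_{n_0}(1)^{1/2}\lesssim\eps e^{-\delta r_0}$. Gr\"onwall's inequality completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{T:INT}}

Suppose that $|\xi|\le1$ on $[1,T]\times\Hy$. Lemma~\ref{L:ENERGY} and the Sobolev embedding on the unit ball around each point give
\[
|\nabla\xi|+|\nabla^2\xi|\lesssim\eps e^{-\delta r}\tau^{3/4}.
\]
We now read~\eqref{E:XI} as an ordinary differential equation at fixed $n$. The quantity $e=(\xi_\tau^2+M^2\xi^2)^{1/2}$ satisfies
\[
\pa_\tau e\le C\tau^{-3/2}e+C\eps e^{-\delta r}\tau^{-5/4}.
\]
Both coefficients are integrable in $\tau$. Hence $|\xi|\lesssim\eps e^{-\delta r}$, with a constant independent of $T$. For small $\eps$ this improves the assumption $|\xi|\le1$, and by continuity the bound holds for all $\tau\ge1$. \qed

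\subsection{Proof of Theorem~\ref{T:MAIN}}

The bound on $h$ and estimate~\eqref{E:BOOSTED} follow from Theorem~\ref{T:WALL} and Lemma~\ref{L:EMBED}.

To prove~\eqref{E:MAIN} and~\eqref{E:BEHIND}, write $d=d_h(x)$ and note that $|d-|x||\lesssim\eps$. Let $T_0\ge4$ be a large absolute constant. For $t\le T_0$ the claims follow from~\eqref{E:FINITE} and the decay of $F'$. For $t\ge T_0$, choose $\omega$ as in~\eqref{E:NORMAL}. There are three cases.

\smallskip\noindent\emph{Case 1: $\zeta\ge-4$.}
The point $(t,de_1)$ lies in $\cC$, with $e^s=t+d$, $z=\zeta$ and $y=0$. We use~\eqref{E:WALL} with $Oe_1=\omega$, together with Lemma~\ref{L:EMBED}. This gives $|\phi(t,x)-F(\zeta)|\lesssim\eps t^{-\delta}\langle\zeta\rangle^{-1/2}$.

\smallskip\noindent\emph{Case 2: $\zeta<-4$ and $d\ge t\tanh2$.}
Put $\tau=\sqrt{-\zeta}$, and let $n$ have direction $\omega$ and $\tanh r=d/t$. Then $r\ge2$, so $(t,x)=\eta(\tau,n)$ by~\eqref{E:NORMAL} and~\eqref{E:Z}. Since $e^r=(t+d)/\tau$, Theorem~\ref{T:INT} gives
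\[
|\phi(t,x)-F(\zeta)|\lesssim\eps\,\tau^{-3/2}(\tau/t)^{\delta}.
\]

\smallskip\noindent\emph{Case 3: $d<t\tanh2$.}
For $T_0$ large, the closed Euclidean unit ball around $(t,x)$ lies in the cone $\{\tau n:r\le3\}$. The continuous map $\tau n\mapsto(t,x)-Z(n)$ sends this ball into itself. By Brouwer's theorem, $(t,x)=\eta(\tau,n)$ for some $(\tau,n)$ with $|\tau n-(t,x)|\lesssim\eps$. It follows that $\tau=\sqrt{-\zeta}+O(\eps)$ and that $\tau$ is comparable to $t$. Theorem~\ref{T:INT} and~\eqref{E:QDECAY} give $|\phi(t,x)-F(\zeta)|\lesssim\eps t^{-3/2}$.

\smallskip
The three cases prove~\eqref{E:MAIN}. Combined with~\eqref{E:QDECAY}, they also prove~\eqref{E:BEHIND}.

It remains to show that $h$ is unique. For fixed $\omega$ we have $d_h(\varrho\omega)=\varrho-h(\omega)+o(1)$ as $\varrho\to\infty$. For large $t$, choose $x_t=\varrho\omega$ with $d_h(x_t)=t$. Then~\eqref{E:MAIN} gives
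\be\label{E:RAY}
\phi(t,x_t)\to Q(0),\qquad |x_t|=t+h(\omega)+o(1).
\ee
If $\tilde h(\omega)\ne h(\omega)$, then $d_{\tilde h}(x_t)^2-t^2\to\pm\infty$. The value of $F$ at this argument tends to $0$ or $\phi_+$, and neither equals $Q(0)$. So~\eqref{E:MAIN} fails for $\tilde h$. \qed

\subsection{Proof of Theorem~\ref{T:MEMORY}}

We start with part (2). Choose $\omega$ with $h(\omega)\neq a\cdot\omega-a^0$. By~\eqref{E:RAY},
\[
|x_t-a|^2-(t-a^0)^2=2t\big(h(\omega)-a\cdot\omega+a^0\big)+o(t)\to\pm\infty .
\]
Thus $\Phi(t-a^0,x_t-a)$ tends to $0$ or $\phi_+$, while $\phi(t,x_t)\to Q(0)$. This proves (2).

For part (1), the function $G$ in~\eqref{E:SYSTEM} depends smoothly on $\kappa$, and hence so do $\psi_O$ and $A(O)$. By rotation invariance it suffices to consider $\omega=e_1$ and $O=\mathrm{Id}$. Let a dot denote the derivative in $\kappa$ at $\kappa=0$, and put
\[
w=\dot\phi+\dot A\cdot\nabla\Phi,\qquad \Psi=\pa_v\Phi=-uF'(|x|^2-t^2).
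\]
Both functions solve the linearized equation on $\{t\ge0\}$. By~\eqref{E:WALL}, $w$ agrees with $\dot\psi\in\bX$ on $\cC\cap\{t\ge4\}$.

We integrate the conserved current $\Psi\,\pa w-w\,\pa\Psi$ over the region $\{t\ge0,\ u\le0,\ v\le e^s\}$. The flux through $u=0$ vanishes, because $\Psi=\pa_v\Psi=0$ there. The flux through $v=e^s$ is a constant multiple of
\[
\int_{\R^2}\int_0^{e^{2s}}(\Psi w_z-w\Psi_z)\,dz\,dy,\qquad\text{where }\Psi=e^{-s}zF'(z+|y|^2).
\]
This tends to zero as $s\to\infty$. Indeed, $w$ and $w_z$ are bounded where $t\ge4$ by Lemma~\ref{L:EMBED}, and where $0\le t\le4$ by the finite-time theory.

Hence the flux through $\{t=0,\ x_1>0\}$ is zero. There $\Psi=x_1F'$ and $\pa_t\Psi=-F'$, so
\[
\int_{x_1>0}F'(|x|^2)\Big(x_1\varphi_1+\varphi_0+2(\dot A\cdot x)F'(|x|^2)\Big)dx=0 .
\]
The terms with $\dot A_2$ and $\dot A_3$ vanish by symmetry, and $\dot A_1=h_1(e_1)$. This is~\eqref{E:H1}.

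Finally, let $Y_l$ be a spherical harmonic of degree $l$. Take $\varphi_0$ or $\varphi_1$ of the form $b(|x|)Y_l(x/|x|)$ with $b\in C_c^\infty(0,\infty)$. By the Funk--Hecke formula, $h_1$ equals $Y_l$ times a radial integral of $b$ times
\[
\int_0^1P_l(\mu)\,d\mu\qquad\text{or}\qquad\int_0^1\mu P_l(\mu)\,d\mu
\]
respectively, where $P_l$ is the Legendre polynomial. The first number is nonzero for odd $l$, and the second for even $l$. We can choose $b$ so that the radial integral is nonzero, and the claim follows by linearity. \qed

\appendix

\section{Spectral-theoretic properties of $\cL_0(\nu)$ and $\cL(\nu)$}\label{A:SPEC}

\begin{proof}[Proof of Lemma~\ref{L:FREE}]
\emph{Step 1: Uniqueness and existence.}
After a Fourier transform in $y$, the equation becomes
\be\label{E:ODE}
4z\psi''+4(\nu+1)\psi'-\varkappa^2\psi=-f,
\ee
where $\varkappa\ge m$ depends on the frequency. The homogeneous equation has the entire solution
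\[
I(z)=\sum_{j\ge0}\frac{(\varkappa^2z/4)^j}{j!\,(\nu+1)\cdots(\nu+j)} .
\]
For $z>0$ this is a nonzero multiple of $z^{-\nu/2}I_\nu(\varkappa\sqrt z)$, with $I_\nu$ the modified Bessel function. It grows like $e^{\varkappa\sqrt z}$ up to a power of $z$.

On either side of zero, the Wronskian of $I$ and any other solution is a multiple of $|z|^{-\nu-1}$. This is not square integrable at zero, since $\re\nu>-\frac12$. So a homogeneous solution in $H^1_{\rm loc}$ is a multiple of $I$ on each side, and by continuity the two multiples agree. The growth of $I$ then gives uniqueness in $\cX$.

Next suppose that the Fourier transform of $f$ in $y$ is smooth and compactly supported in $\Omega$. Such $f$ are dense in each $\cY^k$. The Volterra equation
\[
\psi'(z)=\frac14\int_0^1\theta^\nu(\varkappa^2\psi-f)(\theta z)\,d\theta,\qquad\psi(0)=0,
\]
produces a smooth solution of~\eqref{E:ODE}. After subtracting a multiple of $I$, we may assume that for large $z$ it is proportional to the decaying Bessel solution. The integrations by parts in Step 2 are then legitimate at each frequency. The resulting bounds extend $R_0(\nu)$ to $\cY$ by density.

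\smallskip\noindent\emph{Step 2: The basic estimates.}
Let $\sigma=\re\nu$. Multiply $\cL_0(\nu)\psi=f$ by $-\lambda^{1/2}\bar\psi_z$, take real parts and integrate. We obtain
\begin{align*}
&\int_\Omega\lambda^{1/2}\Big(4\sigma+2-\frac z\lambda\Big)|\psi_z|^2+\frac14\int_\Omega\lambda^{-1/2}\big(|\nabla_y\psi|^2+m^2|\psi|^2\big)\\
&\qquad+\int_{z=-4}\Big(8|\psi_z|^2+\frac12|\nabla_y\psi|^2+\frac{m^2}2|\psi|^2\Big)dy=-\re\int_\Omega\lambda^{1/2}f\bar\psi_z .
\end{align*}
Since $z/\lambda<1$, this implies
\be\label{E:MULT}
(1+4\sigma)\|\lambda^{1/4}\psi_z\|^2+\tfrac14\|\lambda^{-1/4}\nabla_y\psi\|^2+\tfrac{m^2}4\|\lambda^{-1/4}\psi\|^2\le\|f\|_{\cY}\|\lambda^{1/4}\psi_z\| .
\ee
So $R_0(\nu)$ is bounded, locally uniformly for $\sigma>-\frac14$. For $\sigma\ge-\frac18$ we get
\be\label{E:SIGMA}
(1+|\sigma|)\|\psi\|_{\cX}^2\lesssim\|f\|_{\cY}^2 .
\ee
Holomorphy follows from the identity $R_0(\nu)-R_0(\nu')=4(\nu-\nu')R_0(\nu)\pa_zR_0(\nu')$, because $\pa_z:\cX\to\cY$ is bounded.

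We have $\pa_z\cL_0(\nu)=\cL_0(\nu+1)\pa_z$, and $\nabla_y$ commutes with $\cL_0(\nu)$. This gives the commutation relations and~\eqref{E:R1}.

Now multiply the equation by $\bar\psi$, integrate over $z>z_1$ and take imaginary parts:
\[
2\im\nu\int_{z=z_1}|\psi|^2dy=\im\int_{z>z_1}\bar\psi\,(f+4\sigma\psi_z)-4z_1\im\int_{z=z_1}\bar\psi\psi_z\,dy .
\]
We integrate in $z_1$ against $(z_1+5)^{-2}$ and use~\eqref{E:SIGMA}. The result is
\[
|\im\nu|\,\|\lambda^{-1}\psi\|^2\lesssim\|\psi\|_{\cX}\|f\|_{\cY}+(1+|\sigma|)\|\psi\|_{\cX}^2\lesssim\|f\|_{\cY}^2 .
\]
Together with~\eqref{E:SIGMA}, this proves~\eqref{E:R2}.

\smallskip\noindent\emph{Step 3: Weights.}
Let $\vartheta_R(z)$ be a cutoff which is supported in $[1,2R]$, equals one on $[2,R]$, and satisfies $|z\vartheta_R'|\lesssim1$. Put $p=\lambda^\mu\vartheta_R$, so that $|zp'|\lesssim\lambda^\mu$. Testing the equation against $p^2\bar\psi$ gives
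\[
\int p^2\big(4z|\psi_z|^2+m^2|\psi|^2\big)\lesssim\|p\psi\|\big(\|\lambda^\mu f\|+\langle\nu\rangle\|\lambda^\mu\psi_z\|\big).
\]
Let $R\to\infty$. The region $z\le2$ is controlled by $\|\psi\|_{\cX}$, and~\eqref{E:R3} follows.

Let $\mathscr T$ be the space of functions with $\lambda^j\pa^\alpha f\in L^2(\Omega)$ for all $j$ and $\alpha$. If $f\in\mathscr T$, then every derivative of $\psi$ lies in $\cX$ by~\eqref{E:R1}. Applying~\eqref{E:R3} to these derivatives with $\mu=\frac14,\frac34,\frac54,\dots$ in turn, we see that $R_0(\nu)$ is continuous on $\mathscr T$.

Finally let $f\in\mathscr S$, and suppose that $\langle y\rangle^{k-1}\psi\in\mathscr T$. For $0<\theta\le1$, put $p_\theta=\langle y\rangle^k\langle\theta y\rangle^{-k}$. Then
\[
p_\theta\psi=R_0(\nu)\big(p_\theta f-[\Delta_y,p_\theta]\psi\big),
\]
and the argument of $R_0(\nu)$ is bounded in $\mathscr T$ uniformly in $\theta$. Letting $\theta\to0$ gives $\langle y\rangle^k\psi\in\mathscr T$. By induction, $\psi\in\mathscr S$.
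\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:MODES}]
Throughout the proof $\re\nu\ge0$. The coefficients of an element of $\cM(\nu)$ satisfy
\be\label{E:CHAIN}
\cL(\nu)w_j=4(j+1)\pa_zw_{j+1},\qquad w_{J+1}=0 .
\ee
By~\eqref{E:LARGENU}, $\cL(\nu)$ is injective on $\cX$ when $\re\nu$ is large. For such $\nu$ we thus have $\cM(\nu)=\{0\}$.

\smallskip\noindent\emph{Step 1: Raising operators.}
Write~\eqref{E:CHAIN} as $w_j=R_0(\nu)\big(4(j+1)\pa_zw_{j+1}-Ww_j\big)$, and suppose that $w_{j+1}\in\mathscr S$. Multiplication by $W$ maps $\cX^k$ to $\cY^{k+1}$, so~\eqref{E:R1} shows that $w_j\in\cX^k$ for all $k$. Then $Ww_j\in\mathscr S$, and hence $w_j\in\mathscr S$. By downward induction, all the coefficients lie in $\mathscr S$.

The null rotations
\[
N_i=v\pa_{y_i}+2y_i\pa_u=e^s(\pa_{y_i}-2y_i\pa_z),\qquad i=1,2,
\]
are Killing fields of Minkowski space, and they annihilate $\Phi$. They therefore commute with $\cL$ and map $\cM(\nu)$ into $\cM(\nu+1)$. Let $\cM^0(\nu)$ denote their joint kernel in $\cM(\nu)$.

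\smallskip\noindent\emph{Step 2: The joint kernel.}
We claim that
\be\label{E:KERNEL}
\cM^0(\nu)=\{0\}\quad\text{for }\nu\ne1,\qquad \cM^0(1)=\operatorname{span}\{e^sF'\}.
\ee
The level sets of $\zeta=z+|y|^2$ in $\Omega$ are connected. So the coefficients of an element of $\cM^0(\nu)$ have the form $w_j=G_j(\zeta)$, with $G_j$ smooth and rapidly decreasing. On such functions,
\be\label{E:RADIAL}
\cL(\nu)G=-4\zeta G''-4(\nu+2)G'+V''(F)G .
\ee
A smooth solution of $\cL(\nu)G=0$ is determined by $G(0)$, by a Volterra equation as above.

Let $G=G_J\ne0$ be the leading coefficient, and put $w(\rho)=\rho^\nu G(\rho^2)$. This is a nonzero radial function in $H^1(\R^4)$. By~\eqref{E:RADIAL},
\[
Kw=-\nu(\nu+2)\rho^{-2}w\qquad\text{for }\rho>0 .
\]
We multiply by $\rho^3\bar w$ and integrate; the boundary term at $\rho=0$ vanishes. This shows that $\nu(\nu+2)$ is real. Since $\re\nu\ge0$, it follows that $\nu$ is real and nonnegative.

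Recall that $KQ'=-3\rho^{-2}Q'$. If $\nu\neq1$, then $\nu(\nu+2)\ne3$. In that case $w$ and $Q'$ are orthogonal both in $L^2(\rho\,d\rho)$ and for the quadratic form of $K$. This form is then nonpositive on their two-dimensional span. But by (H2) it is positive definite on a subspace of codimension one in the radial functions, a contradiction.

Hence $\nu=1$. Differentiating~\eqref{E:F} shows that $\cL(1)F'=0$, so $G_J=cF'$ with $c\neq0$. If $J\ge1$, then~\eqref{E:CHAIN} gives $\cL(1)G_{J-1}=4JcF''$. The operator~\eqref{E:RADIAL} with $\nu=1$ is symmetric in $L^2((0,\infty),\zeta^2d\zeta)$. Pairing with $F'$, we obtain
\[
0=\int_0^\infty\zeta^2F'F''\,d\zeta=-\int_0^\infty\zeta\,(F')^2\,d\zeta,
\]
which is false. So $J=0$, and~\eqref{E:KERNEL} is proved.

\smallskip\noindent\emph{Step 3: Descent.}
If $\cM(\nu+1)=\{0\}$, then $\cM(\nu)=\cM^0(\nu)$. Starting from large real parts and using~\eqref{E:KERNEL}, we conclude that $\cM(\nu)=\{0\}$ for $\nu\notin\{0,1\}$. We also conclude that $\cM(1)$ is spanned by $e^sF'=-\pa_u\Phi$.

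Finally, by~\eqref{E:KERNEL} the map $(N_1,N_2):\cM(0)\to\cM(1)^2$ is injective. Thus $\dim\cM(0)\le2$, and $\cM(0)$ is spanned by the two solutions $\pa_{y_1}\Phi$ and $\pa_{y_2}\Phi$.
\end{proof}

\section{Embeddings of the weighted spaces}

\begin{lemma}\label{L:EMBED}
Every $\psi\in\bX$ is of class $C^5$, and
\be\label{E:POINTWISE}
\sum_{|\alpha|\le5}|\pa^\alpha\psi|\lesssim e^{-\delta s}\lambda^{-1/2}\|\psi\|_{\bX}.
\ee
The map $\cN:\bX\to\bY$ is smooth, and $\cN(0)=0$, $D\cN(0)=0$.
\end{lemma}

\begin{proof}
For a function $p$ of $z\ge-4$ we have
\[
\sup_z\lambda|p|^2\le\int\big(|p|^2+2\lambda|p||p_z|\big)dz\lesssim\int\big(\lambda^{1/2}|p|^2+\lambda^{3/2}|p_z|^2\big)dz .
\]
We apply this to $p=\pa_{s,y}^\beta(e^{\delta s}\pa^\alpha\psi)$ with $|\beta|\le2$ and $|\alpha|\le5$, and integrate in $(s,y)$. The embedding $H^2(\R^3)\subset C_b(\R^3)$ in these variables gives the regularity and~\eqref{E:POINTWISE}.

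All derivatives of $\Phi$ in the similarity variables are bounded on $\cC$, and so are all derivatives of $V'''$. For $|\alpha|\le8$, the function $\pa^\alpha\cN(\psi)$ is therefore a sum of terms of the form
\[
(\text{bounded function})\times\pa^{\beta_1}\psi\cdots\pa^{\beta_l}\psi,\qquad l\ge2,\quad |\beta_1|+\dots+|\beta_l|\le8 .
\]
At most one factor has order greater than five. We estimate a factor of highest order in the norm $\|e^{\delta s}\lambda^{-1/4}\cdot\|_{L^2(\cC)}$, and all the others by~\eqref{E:POINTWISE}. At least one of these others is present, and it supplies the factor $\lambda^{-1/2}$ that turns the weight $\lambda^{1/4}$ of $\cY$ into $\lambda^{-1/4}$. Hence $\|\cN(\psi)\|_{\bY}\lesssim\|\psi\|_{\bX}^2$ on bounded sets.

Every formal Fr\'echet derivative of $\cN$, and every Taylor remainder, is again a sum of products with at least two factors from $\bX$. The same estimate applies to them, and so $\cN$ is smooth.
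\end{proof}

\end{document}
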